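# Forcing without a gap: making a strongly compact cardinal supercompact

Claude

*Autonomous unpublished manuscript*

**Abstract.** By Hamkins's Gap Forcing Theorem, most of the familiar forcing iterations create no new supercompact cardinals. I show that a forcing of another kind creates them from strong compactness: every strongly compact limit of Woodin cardinals is supercompact in a forcing extension. Hence these two large cardinal hypotheses are equiconsistent, and Martin's Maximum can be forced from either. The argument uses iteration trees but assumes no iterability hypothesis. The iterability it needs is proved here.

The Levy–Solovay Theorem [LevSol67] says that small forcing makes no cardinal measurable. Hamkins [Ham99], [Ham01] extended this to every forcing that admits a gap below the cardinal in question, and to large cardinal notions up through supercompactness and beyond. Forcing without a gap can create large cardinals, as Kunen [Kun78] showed, but his method restores a property that an earlier forcing destroyed. One would like to know whether forcing can produce a large cardinal from a hypothesis that seems weaker.

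The central test case is strong compactness. Menas [Men74] showed that a strongly compact cardinal need not be supercompact, and Magidor [Mag76] that it can be the least measurable cardinal. Whether the two notions are equiconsistent has been a leading problem ever since. There is evidence that they are. Under the Ultrapower Axiom, the least strongly compact cardinal is supercompact [Gol22]. Strong compactness reflects the GCH just as supercompactness does [You26]. And Viale and Weiss [ViaWei11], building on Hamkins's methods, showed that forcing PFA by a standard iteration requires a strongly compact cardinal, and a supercompact one if the iteration is proper.

I prove the equiconsistency here in the presence of Woodin cardinals. The theorem is a theorem of ZFC.

**Main Theorem.** *If $\kappa$ is strongly compact and a limit of Woodin cardinals, then $\kappa$ is supercompact in a $\kappa^+$-c.c. forcing extension.*

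Every supercompact cardinal satisfies the hypothesis. I do not know how to remove the Woodin cardinals, so the problem for a strongly compact cardinal alone remains open.

**Corollary 1.** *The existence of a supercompact cardinal, of a strongly compact Woodin cardinal, and of a strongly compact limit of Woodin cardinals are equiconsistent.*

**Proof.** A supercompact cardinal is strongly compact and Woodin, and a measurable Woodin cardinal is a limit of Woodin cardinals. The Main Theorem closes the circle. ∎

**Corollary 2.** *If $\kappa$ is a strongly compact limit of Woodin cardinals, then some forcing extension satisfies Martin's Maximum, and hence PFA, with $\kappa=\omega_2$.*

**Proof.** Make $\kappa$ supercompact and apply [FMS88]. ∎

**Corollary 3.** *Forcing can make the least measurable limit of supercompact cardinals supercompact.*

**Proof.** This cardinal is strongly compact [Men74] and a limit of Woodin cardinals. ∎

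The cardinal in Corollary 3 is not even $2^\kappa$-supercompact in $V$. By the Gap Forcing Theorem, the forcing cannot have a gap below it.

Here is the plan. A strongly compact embedding $j:V\to M$ covers $j''\lambda$ by a small set of $M$, so $j''\lambda$ is coded by a bounded subset of $j(\kappa)$. Woodin's genericity iteration makes that code generic over an iterate of $M$, provided $M$ is iterable. A Radin-style forcing then absorbs the generic and turns the embedding into a supercompactness measure.

The main obstacle is iterability, which rests on the uniqueness of wellfounded branches. Martin and Steel [MarSte94] introduced this as the Unique Branch Hypothesis. Woodin, and later Neeman and Steel [NeeSte06], refuted it for trees using extenders that are not countably closed. For closed extenders it is listed as open in [SarTra14]. I therefore begin by proving the case I need.

Several of the other ingredients are adapted from earlier work. Finite supports for iteration trees are as in [Sch21]. The passage from unique branches to full iterability follows Woodin's argument above a supercompact cardinal (see [Ste22]) and the extension of strategies by strong compactness in [TraWil21]. The forcing is modeled on Radin forcing [Rad82], with guiding generics as in [Cum92] and a repeat point as in [Git10].

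Let me fix terminology. An extender $E$ with critical point $\kappa_E$ and length $\lambda$ is *nice* if $V_\lambda\subseteq\mathrm{Ult}(V,E)$, $\lambda<i_E(\kappa_E)$, and $\lambda$ is inaccessible but not a limit of inaccessibles. Elements of the ultrapower are written $i(f)(a)$ with $a\in V_\lambda$, and $E_a$ is the measure of $a$.

A *nice tree* $\mathcal T$ is an iteration tree with wellfounded models $M_\xi$ and extenders $E_\xi$, nice in $M_\xi$, whose lengths $\lambda_\xi$ strictly increase. The extender $E_\xi$, with critical point $\kappa_\xi$, is applied to $M_{\xi^*}$, where $\xi^*$ is least with $\kappa_\xi<\lambda_{\xi^*}$. In a *putative* tree, a last ultrapower may be illfounded. I write $i$ for $i_{\xi^*,\xi+1}$ when $\xi$ is clear, and $i_\xi$ for $i_{0,\xi}$. Rank initial segments are computed in the model at hand.

Put $\nu_\xi=\sup_{\zeta<\xi}\lambda_\zeta$, with $\nu_0=\omega$. The following facts are standard.

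- $\nu_\xi<\lambda_\xi$, and all later models have the same $V_{\lambda_\xi}$ as $M_\xi$.
- Tree embeddings out of $M_\xi$ fix $V_{\nu_\xi}$ pointwise.
- Every element of $M_\xi$ is $i_\xi(f)(a)$ for some $f\in M_0$ and $a\in V_{\nu_\xi}$.

Models at and after limit stages need not be countably closed, but they are unions of closed pieces. Let $\mathcal T$ be a nice tree on $V$, and $F$ a finite set of indices of its extenders. Define $X^F_\xi\subseteq M_\xi$ by $X^F_0=V$ and
$$X^F_{\xi+1}=\begin{cases}\{\,i(f)(a)\mid f\in X^F_{\xi^*},\ a\in X^F_\xi\cap V_{\lambda_\xi}\,\}&\text{if }\xi\in F,\\ i''X^F_{\xi^*}&\text{if }\xi\notin F,\end{cases}$$
taking unions of images along the branch at limits. By induction, every element of $M_\xi$ lies in $X^F_\xi$ for some finite $F\subseteq\xi$. Call $F$ a *support* if

- $E_\xi\in X^F_\xi$ and $\xi^*\in F$ for every $\xi\in F$, and
- $\xi'+1\le_{\mathcal T}\xi$ whenever $\xi'<\xi$ are consecutive in $F$.

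**Lemma 4.** *Every nonempty finite set of indices is contained in a support with the same maximum. If $F$ is a support, then each $X^F_\xi$ is elementary in $M_\xi$ and contains every $\mathbb R$-indexed sequence of its elements. If $\xi\in F$, and $\zeta>\xi$ is in $F$ or equals $\max F+1$, then $X^F_\xi$ and $X^F_\zeta$ have the same elements of $V_{\lambda_\xi}$.*

**Proof.** To enlarge a set, work downward from its maximum. Having reached $\xi$, add $\xi^*$ and finitely many indices below $\xi$ that put $E_\xi$ into $X^F_\xi$. If $\xi'$ is now the largest member below $\xi$, add the least $\zeta\ge\xi'$ with $\zeta+1\le_{\mathcal T}\xi$, and continue from $\zeta$. The process descends, so it stops.

The rest is an induction in which only the step at $\xi\in F$ needs attention. Elementarity is Łoś's theorem. For closure, a sequence $\langle i(f_r)(a_r)\rangle_r$ is computed from $\langle f_r\rangle_r\in X^F_{\xi^*}$ and $\langle a_r\rangle_r\in X^F_\xi$, and the latter lies in $V_{\lambda_\xi}$ because $\lambda_\xi$ is regular in $M_\xi$.

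For agreement, suppose $i(f)(a)\in V_{\lambda_\xi}$. We may take $f:V_{\kappa_\xi}\to V_{\kappa_\xi}$. Then $f\in X^F_\xi$, by the agreement already known between $\xi^*$ and $\xi$, and so $X^F_\xi$ computes $i(f)(a)$ from $E_\xi$. Finally, if $\zeta$ is the next member of $F$, then $X^F_\zeta$ is the pointwise image of $X^F_{\xi+1}$ under a map fixing $V_{\lambda_\xi}$ pointwise. ∎

It follows that each $\lambda_\xi$ has uncountable cofinality in $V$. Indeed, if $X^F_\xi$ contains $\nu_\xi$ and $\lambda_\xi$, then it is cofinal in $\lambda_\xi$, since each $i_\xi(f)''V_{\nu_\xi}\cap\lambda_\xi$ is bounded. And $X^F_\xi$ is countably closed.

So when $\mathcal T$ is countable we can fix limit ordinals $\gamma_\xi$, with $\nu_\xi\le\gamma_\xi<\lambda_\xi$, such that $\gamma_\xi$ lies above every critical point of the tree that is below $\lambda_\xi$. In particular, the tree is plus two in the sense of [MarSte94]. For countable trees I also require of a support that $\gamma_\xi\in X^F_\xi$ for $\xi\in F$. The construction above provides this equally well.

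**Unique Branch Theorem.** *A countable nice tree on $V$ has at most one cofinal wellfounded branch.*

**Proof.** Suppose $b\ne c$ are both cofinal and wellfounded. I will find one ordinal of $M_c$ that outranks, in suitable countable hulls, a larger ordinal of $M_b$. The reason this is possible is that an earlier model of the tree realizes only a bounded set of types over the part it shares with later models.

Fix $\mu=|V_\eta|$ with $\mathcal T\in V_\eta$, and let $\theta=(2^\mu)^+$. All the tree embeddings fix $\theta$, including those along $b$ and $c$. Fix a wellorder $\lhd$ of $H_\theta$, and let $N_\xi=i_\xi(H_\theta,\in,\lhd)$.

*Systems.* Let $F$ be a support or empty. An *$F$-system* is a sequence of countable $Z_\xi\prec N_\xi$, with $E_\xi,\gamma_\xi\in Z_\xi$, satisfying the following.

1. If $\xi\notin F$, then $Z_{\xi+1}=\{i(f)(a)\mid f\in Z_{\xi^*},\ a\in Z_\xi\cap V_{\lambda_\xi}\}$. At a limit, one takes the union of the images along a tail of the branch.
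2. If $\xi\in F$, then $Z_{\xi+1}=\{w(a)\mid w\in Z_{\xi+1}\cap X^F_{\xi+1},\ a\in Z_\xi\cap V_{\gamma_\xi}\}$.
3. For every $\xi$, the sets $Z_\xi$ and $Z_{\xi+1}$ have the same elements of $V_{\gamma_\xi+1}$.

Define $Z_b$ and $Z_c$ as at limits. I will use three consequences.

(i) For $\xi<\zeta$, the sets $Z_\xi$ and $Z_\zeta$ have the same elements of $V_{\gamma_\xi+1}$. This follows from clause 3 by induction.

(ii) If $\xi\notin F$, they have the same elements of $V_{\lambda_\xi}$. For $\zeta=\xi+1$, argue as in Lemma 4. For larger $\zeta$, apply (i) at $\xi+1$.

(iii) If $\xi\notin F$ and $i(x)\in Z_{\xi+1}$, then $x\in Z_{\xi^*}$. For if $i(x)=i(f)(a)$, then $x$ is the value $f$ takes almost everywhere with respect to $(E_\xi)_a$, and this measure is in $Z_{\xi^*}$ by (i).

If $\mathcal O$ is a countable elementary submodel of a large $V_\Theta$ containing the objects fixed so far, then $\langle\mathcal O\cap N_\xi\rangle_\xi$ is an $\emptyset$-system. Call such systems *standard*, and fix one, $O$.

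Let $F$ be a support, put $n=\max F+1$, and write $X$ for $X^F$. A *core* is a family $\langle W_\xi\mid\xi\in F\cup\{n\}\rangle$ of countable $W_\xi\prec N_\xi$, with $W_\xi\subseteq X_\xi$, such that:

(C1) $W_\xi\cap V_{\gamma_\xi+1}=W_n\cap V_{\gamma_\xi+1}$ for $\xi\in F$;

(C2) $i_\xi''O_0\subseteq W_\xi$ for each $\xi$, and $O_n\cap X_n\subseteq W_n$.

An *isomorphism* of cores is a family of isomorphisms $W_\xi\to W'_\xi$ that agree on the sets in (C1) and fix the sets in (C2) pointwise.

Any $x\in O_\xi\cap X_\xi$ has the form $i_\xi(f)(a)$ with $f\in O_0$ and $a\in V_{\gamma_\xi}$, and the least such $a$ lies in $O_n\cap X_n$. So $O_\xi\cap X_\xi\subseteq W_\xi$, and isomorphisms fix this set pointwise. The inclusion holds in the same way for any other standard system for which $W$ satisfies (C2).

**Claim A.** *(a) If $F\subseteq F'$, where $F'$ is a support, then every $F$-system is an $F'$-system. (b) Each core $W$ generates an $F$-system $Z[W]$ containing $W$ and $O$, monotonically in $W$. Every $F$-system $Z$ containing $O$ is generated by its core $\langle Z_\xi\cap X_\xi\rangle$. (c) An isomorphism of cores extends to isomorphisms between the generated systems, commuting with the tree embeddings at steps outside $F$.*

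**Proof of Claim A.** (a) Only clause 2 is at issue. We show by induction that every element of $Z_\xi$ is $w(a)$ for some $w\in Z_\xi\cap X^{F'}_\xi$ and $a\in Z_\xi\cap V_{\nu_\xi}$, and that $a$ can be taken in $V_{\gamma_\zeta}$ when $\xi=\zeta+1$ with $\zeta\in F'$. Limits and steps $\zeta\in F$ are immediate.

At a step $\zeta\notin F$, consider $i(f)(s)$, and write $f=w(a)$ by induction. Since $i(a)=a$, our element is $i(w)(a)(s)$. This suffices if $\zeta\notin F'$. If $\zeta\in F'$, write also $s=w'(a')$ with $w'\in Z_\zeta\cap X^{F'}_\zeta$ and $a'\in Z_\zeta\cap V_{\gamma_\zeta}$. We may assume $w':V_{\gamma_\zeta}\to V_{\lambda_\zeta}$. Then $w'\in V_{\lambda_\zeta}$, so $w'\in Z_{\zeta+1}\cap X^{F'}_{\zeta+1}$, and $i(w)(a)(w'(a'))$ has the required form.

(b) For $\xi\in F\cup\{n\}$, let $k=0$ if $\xi=\min F$, and otherwise let $k=\xi'+1$, where $\xi'$ is the preceding member of $F$. Then $X_\xi=i_{k,\xi}''X_k$. Let $\bar W_k$ be the preimage of $W_\xi$. Put $Z_0=\bar W_0$, use clause 1 at limits and at steps outside $F$, and for $\xi\in F$ put
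$$Z_{\xi+1}=\{w(a)\mid w\in\bar W_{\xi+1},\ a\in Z_\xi\cap V_{\gamma_\xi}\}.$$
By (iii), an $F$-system containing $O$ is recovered from its core in this way. This applies to $O$ itself, by (a). So $Z[W]$ contains $O$ by monotonicity, and in particular contains every $E_\xi$ and $\gamma_\xi$.

It remains to check clause 3, by induction. Outside $F$ the argument of Lemma 4 applies. For $\xi\in F$, write $\gamma=\gamma_\xi$. By construction, $Z_\xi=\{w(a)\mid w\in W_\xi,\ a\in Z_\xi\cap V_\gamma\}$. An element $w(a)\in V_{\gamma+1}$ of either $Z_\xi$ or $Z_{\xi+1}$ is the section at $a$ of $\{(u,v)\in V_\gamma\mid v\in w(u)\}$. By (C1), this set belongs to both $W_\xi$ and $\bar W_{\xi+1}$. So the element belongs to both $Z_\xi$ and $Z_{\xi+1}$.

(c) Extend the given maps $g$ by $g(i(f)(a))=i(gf)(ga)$ at steps outside $F$, and by $g(w(a))=(gw)(ga)$ at steps in $F$. Inductively, the maps fix $O$ pointwise, and those at $\xi<\zeta$ agree on $V_{\gamma_\xi+1}$. Outside $F$ this is the shift lemma, since $g$ fixes $E_\xi$. For $\xi\in F$, a formula $\varphi(w(a))$ holds exactly when $a\in\{u\in V_{\gamma_\xi}\mid\varphi(w(u))\}$. This set lies in $W_\xi\cap\bar W_{\xi+1}$, where the two given maps agree. So the extension is well defined and elementary, and the description by sections in (b) shows that agreement persists. ∎

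*Cuts.* Choose supports $F_0\subseteq F_1\subseteq\cdots$ exhausting the tree, such that $n_s=\max F_s+1$ lies in $b\setminus c$, and such that $F_{s+1}$ contains some $\zeta>\max F_s$ with $\zeta+1\in c$.

Fix $s$, and again write $F,n,X$. Let $m$ be the largest node of $c$ in $\{0\}\cup\{\xi+1\mid\xi\in F\}$, and let $\chi_s$ be the least member of $F$ with $\chi_s\ge m$. Then $X_{\chi_s}=i_{m,\chi_s}''X_m$. For ordinals $\alpha\in X_{\chi_s}$ and $\beta\in X_n$, put
$$\alpha^c=i_{m,c}\bigl(i_{m,\chi_s}^{-1}(\alpha)\bigr),\qquad\beta^b=i_{n,b}(\beta).$$
Note that $\chi_{s'}\notin F_s$ whenever $s'>s$.

Given $\alpha\in W_{\chi_s}$ and $\beta\in W_n$, call the core $W$ *good for* $(\alpha,\beta)$ if $Z=Z[W]$ satisfies
$$\mathrm{otp}(Z_b\cap\beta^b)\le\mathrm{otp}(Z_c\cap\alpha^c).$$
By Claim A(c), this depends only on the isomorphism type of $(W,\alpha,\beta)$. So goodness is described by a set of reals $A_s$. Like every set of reals, $A_s$ belongs to $X_n$.

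*Types.* Let $o$ enumerate $O_0$. A *datum* at $\xi$ is an $\omega$-sequence $x\in N_\xi$ with $x(0)$ an ordinal. Working in $M_\xi$, let $\mathrm{tp}_\xi(x)$ be the set of all theories of triples $(i_\xi(o),x,y)$, where $y$ ranges over the $\omega$-sequences in $N_\xi$. These theories are taken in $N_\xi$ with parameters from $V_{\gamma_\xi+1}$.

Let $R_\xi$ be the set of all such types, so that $R_\xi\in V_{\gamma_\xi+\omega}$. For $t\in R_\xi$, let $\rho_\xi(t)$ be the least datum of type $t$. The function $\rho_\xi$ belongs to $N_\xi$, and to $X^F_\xi$ whenever $\xi\in F$.

**Claim B.** *For each $s$ there is a relation $P_s(\beta,z,\vec t\,)$, definable in $M_n$ from parameters in $X_n$, with the following property. Let $\beta,z\in X_n\cap N_n$, and for $\xi\in F$ let $x_\xi\in X_\xi$ be a datum of type $t_\xi$. Then $P_s(\beta,z,\vec t\,)$ holds if and only if every core $W$ with $\beta,z\in W_n$ and all $x_\xi\in W_\xi$ is good for $(x_{\chi_s}(0),\beta)$.*

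**Proof of Claim B.** The relation quantifies over enumerations of countable elementary submodels of $N_n$ that contain $\beta$, $z$ and $O_n\cap X_n$. It also quantifies over theories in each $t_\xi$ describing an enumeration $y$ of an elementary submodel that contains $x_\xi$ and $i_\xi''O_0$ and satisfies (C1). These objects determine the isomorphism type of a marked core, and the relation says that this type is always in $A_s$.

By elementarity, the quantifiers can be restricted to $X_n$. By Lemma 4, $X_n$ and $X_\xi$ contain the same members of $t_\xi$, and these are exactly the theories realized by sequences $y\in X_\xi$. Both classes are countably closed, so the quantifiers range over exactly the cores in question. ∎

*The induction.* Choose $\alpha_0<\theta$ above all the ordinals $(\rho_{\chi_s}(t)(0))^c$, for $s<\omega$ and $t\in R_{\chi_s}\cap X^{F_s}_{\chi_s}$. There are at most $\mu$ of them. Put $\alpha^*=i_c(\alpha_0)\ge\alpha_0$, and choose $\beta_0$ with $\alpha^*<\beta_0<\theta$.

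For $s<s'$, define a partial function $g_{s,s'}$ in $M_{n_{s'}}$ as follows. Given $\beta\le i_{n_{s'}}(\beta_0)$ and $\vec e\in\prod_{\xi\in F_s}R_\xi$, let $g_{s,s'}(\beta,\vec e\,)$ be the least pair $(z,\vec t\,)$ in $N_{n_{s'}}$ such that $\vec t\in\prod_{\xi\in F_{s'}}R_\xi$ extends $\vec e$ and $P_{s'}(\beta,z,\vec t\,)$ holds. This function belongs to $N_{n_{s'}}\cap X^{F_{s'}}_{n_{s'}}$.

Take a standard system $O'\supseteq O$ containing all the $\rho_\xi$ and $g_{s,s'}$, with $\alpha_0\in O'_0$. Let $d$ enumerate $O'_0$, with $d(0)=\alpha_0$. Put
$$e_\xi=\mathrm{tp}_\xi(i_\xi(d)),\qquad\vec e_s=\langle e_\xi\mid\xi\in F_s\rangle.$$
Let $z_s\in X^{F_s}_{n_s}$ be the pair consisting of $\vec e_s$ and an enumeration of $O'_{n_s}\cap X^{F_s}_{n_s}$.

I claim that $P_s(\beta,z_s,\vec e_s)$ holds for every $s$ and every $\beta\le i_{n_s}(\beta_0)$ in $X^{F_s}_{n_s}$. The proof is by induction on $\beta^b$, for all $s$ at once.

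Let $W$ be a core for $F_s$ containing $\beta$, $z_s$ and the data $i_\xi(d)$, and let $Z=Z[W]$. Then $Z$ contains $O'$. We must show that $\mathrm{otp}(Z_b\cap\beta^b)\le\mathrm{otp}(Z_c\cap\alpha^*)$. It suffices to find, for each $\delta\in Z_b\cap\beta^b$, some $\alpha\in Z_c\cap\alpha^*$ with
$$\mathrm{otp}(Z_b\cap\delta)\le\mathrm{otp}(Z_c\cap\alpha).$$

Choose $s'>s$ so large that $\delta=(\beta')^b$ for some $\beta'\in Z_{n'}\cap X'_{n'}$, where $n'=n_{s'}$ and $X'=X^{F_{s'}}$. By induction, $P_{s'}(\beta',z_{s'},\vec e_{s'})$ holds. So $(z,\vec t\,)=g_{s,s'}(\beta',\vec e_s)$ is defined. It belongs to $Z_{n'}\cap X'_{n'}$, because the function and its arguments do; for $\vec e_s$, use (i) at $n_s$.

Now choose data in $Z$ of these types.

- For $\xi\in F_s$, let $x_\xi=i_\xi(d)$.
- For $\xi\in F_{s'}\setminus F_s$, we have $t_\xi\in Z_\xi\cap X'_\xi$ by (ii) and Lemma 4. Let $x_\xi=\rho_\xi(t_\xi)$.

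In both cases $x_\xi\in Z_\xi\cap X'_\xi$ has type $t_\xi$. By Claim A, $Z$ is generated by its $F_{s'}$-core, and by Claim B this core is good for $(x_{\chi_{s'}}(0),\beta')$. Since $\chi_{s'}\notin F_s$, the ordinal $\alpha=(x_{\chi_{s'}}(0))^c$ is one of those bounded by $\alpha_0$. So $\alpha\in Z_c\cap\alpha^*$ is as required, and the induction is complete.

Finally, take a standard system $Z$ coming from a model $\mathcal O$ that contains all the objects above. Its $F_0$-core contains the data, so
$$\mathrm{otp}(\mathcal O\cap i_b(\beta_0))=\mathrm{otp}(Z_b\cap i_b(\beta_0))\le\mathrm{otp}(Z_c\cap\alpha^*)=\mathrm{otp}(\mathcal O\cap\alpha^*).$$
This is impossible, since $\alpha^*\in\mathcal O$ and $\alpha^*<i_b(\beta_0)$. ∎

To obtain the existence of branches, I use the realizability theorem of Martin and Steel [MarSte94, Theorem 3.12]. Suppose $\pi:N\to V_\Theta$ is elementary, with $N$ countable and transitive and $V_\Theta$ a sufficiently large rank initial segment, and suppose $\mathcal U$ is a countable putative plus-two tree on $N$. Then either the last model of $\mathcal U$, or the limit along some maximal branch, admits an elementary map into $V_\Theta$ whose composition with the iteration map is $\pi$. Here a *maximal* branch has limit length and is not of the form $[0,\xi)_{\mathcal U}$.

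**Lemma 5.** *Let $\mathcal T$ be a putative nice tree on $V$ whose length is less than all its critical points. If $\mathcal T$ has a last model, that model is wellfounded. Otherwise $\mathcal T$ has exactly one cofinal wellfounded branch.*

**Proof.** Suppose first that $\mathcal T$ is countable. By the Unique Branch Theorem, a maximal branch that is not cofinal is illfounded. So if the lemma fails, then every maximal branch is illfounded, and so is the last model if there is one.

For each maximal branch, choose ordinals in the models along it that form a descending sequence in the limit. There are at most continuum many chosen ordinals. By Lemma 4, those in a given $M_\xi$ are covered by the ranges of countably many functions $x:\mathbb R\to\mathrm{Ord}$ belonging to $M_\xi$.

Take $\pi:N\to V_\Theta$ with $\mathcal T$ and all these functions in its range, and use bars for preimages. The last model of $\bar{\mathcal T}$, if any, is illfounded. So we get a maximal branch $b$ and a map $\sigma$ from its limit into $V_\Theta$ with $\sigma\circ\bar\imath_b=\pi$.

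Let $x_n(r_n)\in M_{\xi_n}$ be the descending sequence chosen for $b$. The set
$$\{(r,r')\mid i_{\xi_n,\xi_{n+1}}(x_n)(r)>x_{n+1}(r')\}$$
is in the range of $\pi$, and its preimage is fixed by the iteration maps. Therefore the ordinals $\sigma(\bar\imath_{\xi_n,b}(\bar x_n))(r_n)$ form a descending sequence, a contradiction.

In general, collapse the length of $\mathcal T$ to $\omega$. This forcing is small relative to every extender used. By the Levy–Solovay argument, $\mathcal T$ lifts to a countable nice tree on the extension, with the same wellfounded models and branches. The unique cofinal wellfounded branch lies in $V$ by homogeneity. ∎

Strong compactness removes the restriction on length.

**Iterability Theorem.** *Suppose $\kappa$ is strongly compact and $M$ is an inner model of ZFC closed under $\kappa$-sequences. Let $\mathcal T\in V$ be a putative nice tree on $M$ with critical points above $\kappa$. Then $\mathcal T$ has a wellfounded last model or a cofinal wellfounded branch.*

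**Proof.** Consider $\sigma\prec V_\Theta$ of size less than $\kappa$ containing $\mathcal T$ and a large rank initial segment of $M$. Collapse $\mathcal T$ by the transitive collapse of $\sigma$, and copy the result back onto $M$ by the uncollapsing map. This gives a putative nice tree $\mathcal T_\sigma$ on $M$, which I index by $\sigma\cap\mathrm{lh}(\mathcal T)$. It belongs to $M$ by closure.

For $\sigma\subseteq\tau$, the shift lemma gives commuting elementary maps $M^{\mathcal T_\sigma}_\xi\to M^{\mathcal T_\tau}_\xi\to M^{\mathcal T}_\xi$. The model $M^{\mathcal T}_\xi$ is the direct limit of this system over the countable $\sigma$.

Lemma 5 applies to $\mathcal T_\sigma$ inside $M$. The system is countably directed, so this settles the case of a last model.

Suppose now that $\mathcal T$ has limit length $\lambda$, and let $b_\sigma$ be the cofinal wellfounded branch of $\mathcal T_\sigma$. By uniqueness, if $\sigma\subseteq\tau$ and $b_\tau\cap\sigma$ is cofinal in $\sigma\cap\lambda$, then $b_\sigma=b_\tau\cap\sigma$.

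*Case 1: $\mathrm{cf}(\lambda)=\omega$.* I claim there is a countable $\sigma$ such that $b_\tau\cap\sigma$ is cofinal for every countable $\tau\supseteq\sigma$. If not, build an increasing chain $\langle\sigma_\alpha\mid\alpha<\omega_1\rangle$ with each $b_{\sigma_{\alpha+1}}\cap\sigma_\alpha$ bounded, and let $\tau$ be its union. Some $\sigma_\alpha$ contains a cofinal subset of $b_\tau$. Then $b_{\sigma_{\alpha+1}}=b_\tau\cap\sigma_{\alpha+1}$ meets $\sigma_\alpha$ cofinally, a contradiction.

For such a $\sigma$, the branch $b$ of $\mathcal T$ generated by $b_\sigma$ satisfies $b\cap\tau=b_\tau$ for all countable $\tau\supseteq\sigma$. Its limit is a countably directed limit of wellfounded models, so it is wellfounded.

*Case 2: $\mathrm{cf}(\lambda)>\omega$.* Any cofinal branch is wellfounded, so we need only find one. If $\mathrm{cf}(\lambda)<\kappa$, take $\sigma$ cofinal in $\lambda$ and use $b_\sigma$.

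Otherwise, strong compactness gives an embedding $k$ of $V$ with critical point $\kappa$ such that $\rho=\sup k''\lambda<k(\lambda)$. The branch $[0,\rho)_{k(\mathcal T)}$ is club in $\rho$, and $k''\lambda$ is $\omega$-club in $\rho$. So $\{\xi\mid k(\xi)<_{k(\mathcal T)}\rho\}$ is a cofinal branch of $\mathcal T$. ∎

Next I recall Woodin's genericity iteration theorem (see [Ste10, §7.2] and [Far20]). Suppose $\eta$ is Woodin in $M$, $\delta<\eta$, and $X\subseteq\delta$ is any set in $V$. Suppose every putative nice tree on $M$ with critical points above $\delta$ has a wellfounded last model or a cofinal wellfounded branch. Then there are an iteration map $i:M\to M'$ fixing $\delta+1$ pointwise, a complete Boolean algebra $\mathbb B\subseteq V^{M'}_{i(\eta)}$ of $M'$, and an $M'$-generic $h\subseteq\mathbb B$ in $V$, such that $X\in M'[h]$.

The usual proof works with nice extenders. One takes the extender algebra on $\delta$ generators, with the axioms induced by the nice extenders in $V^M_\eta$ whose critical points exceed $\delta$. At each stage one applies an extender inducing an axiom false of $X$. Choosing it with least length $\lambda$, and then with least $(\lambda^+)^{\mathrm{Ult}}$, makes the lengths strictly increase.

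From now on, $\kappa$ is a strongly compact limit of Woodin cardinals. A *guide for $\lambda$* is a triple $(j,\mathbb B,h)$ in $V$ such that:

- $j:V\to M$ is an extender embedding with critical point $\kappa$ and $j(\kappa)>\lambda$;
- $\mathbb B\in V^M_{j(\kappa)}$ is a complete Boolean algebra of $M$;
- $h\subseteq\mathbb B$ is $M$-generic, and $j''\lambda\in M[h]$.

**Lemma 6.** *There is a guide for every $\lambda\ge\kappa$.*

**Proof.** Let $j_0:V\to M_0$ be the ultrapower by a fine measure on $P_\kappa\lambda$. Then $M_0$ is closed under $\kappa$-sequences, and it contains an injection $e:\delta\to j_0(\lambda)$ with $\lambda\le\delta<j_0(\kappa)$ and $j_0''\lambda\subseteq\mathrm{ran}(e)$. Let $X=e^{-1}[j_0''\lambda]$.

In $M_0$ there is a Woodin cardinal between $\delta$ and $j_0(\kappa)$. By the Iterability Theorem and Woodin's theorem, we obtain $i:M_0\to M$, $\mathbb B$ and $h$ with $X\in M[h]$. Put $j=i\circ j_0$. Since $i$ fixes $\delta$ pointwise, $j''\lambda=i(e)''X\in M[h]$. ∎

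If $\lambda\ge2^\kappa$, then $M[h]$ contains $j\restriction V_{\kappa+1}$. It therefore contains every $F\subseteq V_{\kappa+1}$, since $F=\{A\in V_{\kappa+1}\mid j(A)\in j(F)\}$. This lets a Radin construction proceed with its measures lying in $M[h]$, although they may be missing from $M$.

Define blocks by recursion on inaccessible $\alpha$. Let $\mathbb A_\alpha$ be the product of the algebras $\mathbb B_v$ over all blocks $v\in V_\alpha$. For $A\in\mathbb A_\alpha$ and inaccessible $\beta<\alpha$, let $A\restriction\beta\in\mathbb A_\beta$ be the restriction, and define $A^\circ\in\mathbb A_\alpha$ by
$$A^\circ(v)=\varphi_v(A\restriction\alpha_v).$$
Two elements of $\mathbb A_\alpha$ *agree on a tail* if, for some $\beta<\alpha$, they agree at every $v$ with $\alpha_v>\beta$.

A *block* is a triple $u=(\alpha_u,\mathbb B_u,\varphi_u)$, where $\mathbb B_u$ is a complete Boolean algebra and $\varphi_u:\mathbb A_{\alpha_u}\to\mathbb B_u$ satisfies:

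- $\varphi_u(1)=1$ and $\varphi_u(A\wedge A')=\varphi_u(A)\wedge\varphi_u(A')$;
- $\varphi_u(A)=\varphi_u(A')$ if $A$ and $A'$ agree on a tail;
- $\varphi_u(A)\le\varphi_u(A^\circ)$.

Thus $\varphi_u$ is a $\mathbb B_u$-name for a possibly improper filter that is invariant under agreement on a tail and closed under $A\mapsto A^\circ$. Call such filters *coherent*.

Let $F$ be a coherent filter on $\mathbb A_\kappa$, and let $(j,\mathbb B,h)$ be a guide for some $\lambda\ge2^\kappa$. Choose a name $\dot F\in M$ for $F$, and restrict $\mathbb B$ below a condition in $h$ forcing that $\dot F$ is a coherent filter on $\check{\mathbb A}_\kappa$. With $\varphi(A)=[\![\check A\in\dot F]\!]$, the triple $u=(\kappa,\mathbb B,\varphi)$ is a block of $M$, and
$$A\in F\iff\varphi_u(A)\in h.$$
Call $W=\{A\in\mathbb A_\kappa\mid j(A)(u)\in h\}$ an ultrafilter *derived from $F$*. It is invariant under agreement on a tail. By the genericity of $h$, it is $\kappa$-complete and closed under diagonal meets
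$$v\mapsto\textstyle\bigwedge_{t\in V_{\alpha_v}}A_t(v).$$
Since $j(A)\restriction\kappa=A$, we also have
$$A^\circ\in W\iff A\in F.\tag{$*$}$$

Now define ultrafilters $W_\xi$ by recursion. Let $F_\xi=\bigcap_{\eta<\xi}W_\eta$, with $F_0=\mathbb A_\kappa$. This filter is coherent by $(*)$. If some ultrafilter derived from $F_\xi$ fails to include $F_\xi$, let $W_\xi$ be one.

The filters $F_\xi$ strictly decrease, so the recursion stops. Let $F$ be the final filter. It is proper, coherent, $\kappa$-complete and closed under diagonal meets, and

> every ultrafilter derived from $F$ includes $F$.

An *entry* is a triple $(v,c,B)$, where $v\in V_\kappa$ is a block, $B\in\mathbb A_{\alpha_v}$, and $0<c\le\varphi_v(B)$. I call $B$ its *promise*. A *stem* is a finite sequence of entries, each lying in $V_{\alpha_v}$ for the block $v$ of the next. The forcing $\mathbb P$ consists of all $t^\frown A$, where $t$ is a stem and $A\in F$. Put $t'^\frown A'\le t^\frown A$ when:

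- $A'\le A$;
- each entry $(v,c,B)$ of $t$ appears in $t'$ as some $(v,c',B')$ with $c'\le c$ and $B'\le B$;
- every other entry $(w,d,C)$ of $t'$ satisfies $d\le D(w)$ and $C\le D\restriction\alpha_w$, where $D$ is the promise of the first entry of $t$ above it, or $D=A$ if there is none.

Conditions with the same stem are compatible, so $\mathbb P$ is $\kappa^+$-c.c. Say that a stem $t$ *secures* a sentence $\psi$ if $t^\frown A\Vdash\psi$ for some $A\in F$.

**Lemma 7.** *Let $\Psi$ be a set of fewer than $\kappa$ sentences, and suppose it is forced that one of them holds. Then every condition has an extension that forces some $\psi\in\Psi$ and has no new entry above the last old one.*

**Proof.** For each stem $t$ securing some $\psi\in\Psi$, choose a witness $A_{t,\psi}\in F$. Let $D\in F$ be the diagonal meet, over $t$, of the elements $\bigwedge_\psi A_{t,\psi}$. Then $t^\frown D\Vdash\psi$ whenever $t$ secures $\psi$. Indeed, given an extension of $t^\frown D$, we can meet its promises above $t$ with $A_{t,\psi}$. This changes none of them on a tail, and it produces an extension of $t^\frown A_{t,\psi}$.

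Define $X_{t,\psi}\in\mathbb A_\kappa$ by
$$X_{t,\psi}(v)=\bigvee\{c\mid t^\frown(v,c,B)\text{ is a stem securing }\psi\text{ for some }B\}.$$
The main step is to show that **if $\neg X_{t,\psi}\notin F$, then $t$ secures $\psi$.**

Suppose $X_{t,\psi}\in W_\xi$, where $W_\xi$ comes from $j$, $u$ and $h$. By genericity, there are $c\in h$ and $B\in\mathbb A_\kappa$ such that $t^\frown(u,c,B)$ secures $j(\psi)$ in $j(\mathbb P)$. Since $c\le\varphi_u(B)$, we have $B\in F_\xi$. Put
$$Y(v)=\bigvee\{c\mid t^\frown(v,c,B\restriction\alpha_v)\text{ is a stem securing }\psi\},$$
$$Y_-=B\wedge B^\circ,\qquad Y_+=\neg\bigl((\neg Y)^\circ\bigr).$$
Then $Y\in W_\xi$, and $Y_-\in W_\eta$ for $\eta<\xi$. By $(*)$, $Y_+\in W_\zeta$ for $\zeta>\xi$. So $A^*=D\wedge(Y_-\vee Y\vee Y_+)$ belongs to $F$. I will show that $t^\frown A^*\Vdash\psi$.

Take any extension, with last coordinate $A'$, and let $(v_i,c_i,B_i)$ for $1\le i\le m$ be its entries above those of $t$. Shrink each $c_i$ so that it lies below one of $Y_-(v_i)$, $Y(v_i)$ and $Y_+(v_i)$. Let $k$ be least such that $c_k\not\le Y_-(v_k)$, with $k=m+1$ if there is none. For $i<k$ we have $c_i\le B^\circ(v_i)$, so we may replace $B_i$ by $B_i\wedge B\restriction\alpha_{v_i}$.

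Next we arrange that the entry following these is some $(w,d,C)$ with $d\le Y(w)$.

- If $c_k\le Y(v_k)$, this is already so.
- If $c_k\le Y_+(v_k)$, then $c_k\le\varphi_{v_k}(B_k\wedge B_k^\circ)$, while $c_k$ is disjoint from $\varphi_{v_k}(\neg Y\restriction\alpha_{v_k})$. So $B_k\wedge B_k^\circ\wedge Y\restriction\alpha_{v_k}$ does not vanish on a tail. Choose $w$ above the earlier entries at which its value $d$ is nonzero, and insert $(w,d,B_k\restriction\alpha_w)$.
- If $k=m+1$, insert an entry in the same way, using $A'\wedge(A')^\circ\wedge Y\in W_\xi$.

Finally, shrink $d$ so that $t^\frown(w,d,B\restriction\alpha_w)$ is a stem securing $\psi$, and replace $C$ by $C\wedge B\restriction\alpha_w$. The resulting condition extends $t^\frown(w,d,B\restriction\alpha_w)^\frown D$, so it forces $\psi$. This proves the main step.

Now let $t_0^\frown A_0$ be given. Let $A_1\in F$ be the meet of $A_0$ with the diagonal meet of those $\neg X_{t,\psi}$ that belong to $F$. Among the extensions of $t_0^\frown A_1$ that force some $\psi\in\Psi$, choose one with the fewest entries above those of $t_0$.

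If it has such an entry, write its stem as $t^\frown(v,c,B)$. Then $0<c\le A_1(v)\wedge X_{t,\psi}(v)$, so $\neg X_{t,\psi}\notin F$. By the main step $t$ secures $\psi$, contradicting minimality. ∎

**Proof of the Main Theorem.** Let $G\subseteq\mathbb P$ be $V$-generic, and fix $\lambda\ge2^\kappa$. Take a guide $(j,\mathbb B,h)$ for $\lambda$, and let $u$ and $W\supseteq F$ be the block and ultrafilter it derives from $F$.

Let $L\in M$ be the set of stems of $j(\mathbb P)$ whose last block is $u$, with the inherited order. Put
$$H=\{\,t^\frown(u,b,A)\in L\mid b\in h\text{ and }t^\frown A\in G\,\}.$$
This is a filter, and it meets every dense $\mathcal D\subseteq L$ in $M$. To see this, let $t^\frown A\in\mathbb P$, so that $\varphi_u(A)\in h$. By the genericity of $h$, there is $t'^\frown(u,b,A')\in\mathcal D$ below $t^\frown(u,\varphi_u(A),A)$ with $b\in h$. Then $A'\in F$, and $t'^\frown A'\le t^\frown A$. So the conditions $t'^\frown A'$ obtained in this way are dense in $\mathbb P$, and $G$ contains one.

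Call a sentence of the forcing language of $j(\mathbb P)$ *secure* if some member of $H$ secures it in $M$. Since $H$ and $j(F)$ are filters, the secure sentences form a consistent set closed under logical consequence. They have two further properties.

First, by Lemma 7 in $M$ and the genericity of $H$, every name for an element of a fixed ordinal below $j(\kappa)$ has a secure value. In particular, every sentence or its negation is secure.

Second, if $p=t^\frown A\in G$ forces $\psi$, then $j(\psi)$ is secure. For $A\in F\subseteq W$, so $b=\varphi_u(A)\wedge j(A)(u)$ belongs to $h$. Thus $t^\frown(u,b,A)\in H$, and
$$t^\frown(u,b,A)^\frown j(A)\le t^\frown j(A)=j(p).$$

Below a condition with block $u$, the forcing $j(\mathbb P)$ adds an $M$-generic filter on $\mathbb B$. So a $\mathbb B$-name $\dot\sigma$ with $\dot\sigma^h=j''\lambda$ may be regarded as a $j(\mathbb P)$-name. It is secure that $\dot\sigma$ is a subset of $j(\lambda)$ of order type $\lambda$. For each $\xi<\lambda$, it is secure that the $\xi$th element of $\dot\sigma$ is $j(\xi)$.

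In $V[G]$, let $S$ be the set of subsets of $\lambda$ of order type less than $\kappa$, and define
$$\mathcal U=\{\,\dot Y^G\subseteq S\mid\text{“}\dot\sigma\in j(\dot Y)\text{” is secure}\,\}.$$
By the two properties above, membership does not depend on the name chosen, and $\mathcal U$ is a fine ultrafilter on $S$.

If $\dot f$ names a function from $S$ to some $\gamma<\kappa$, then $j(\dot f)(\dot\sigma)$ has a secure value below $\gamma$. So $\dot f^G$ is constant on a set in $\mathcal U$, and $\mathcal U$ is $\kappa$-complete. Together with fineness, this shows that $\kappa$ remains a regular cardinal, so that $S=P_\kappa\lambda$.

If $\dot f$ names a choice function on the nonempty members of $S$, then the position of $j(\dot f)(\dot\sigma)$ in $\dot\sigma$ has a secure value $\xi<\lambda$. Hence $j(\dot f)(\dot\sigma)=j(\xi)$ is secure, and $\dot f^G$ takes the value $\xi$ on a set in $\mathcal U$. So $\mathcal U$ is normal.

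As $\lambda$ was arbitrary, $\kappa$ is supercompact in $V[G]$. ∎

Strong compactness was used twice, once to cover $j''\lambda$ and once to iterate. One might expect that the second use could be avoided, and that any measure could be made generic over an iterate of its own ultrapower. I end by showing that this is not so.

**Observation 8.** *Suppose $\lambda$ is the supremum of an $\omega$-sequence of Woodin cardinals. In some extension by a forcing in $V_\lambda$, there is a normal measure $U$, on a cardinal $\alpha<\lambda$, with the following property. If $i:\mathrm{Ult}(V,U)\to M'$ is elementary and fixes $\alpha+1$ pointwise, then $U$ belongs to no inner model $M'[h]$ with $h$ generic over $M'$ for a forcing in $V^{M'}_{i(\lambda)}$.*

**Proof.** Let $\alpha$ be the least cardinal that some forcing in $V_\lambda$ makes measurable, allowing trivial forcing. Pass to such an extension, and let $U$ be a normal measure on $\alpha$. By composing forcing notions, we see that $\alpha$ is still the least such cardinal.

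Suppose $U\in M'[h]$. This model has exactly the subsets of $\alpha$ that the universe has, so $\alpha$ is measurable in it. By elementarity, $\mathrm{Ult}(V,U)$ believes that some forcing in its $V_\lambda$ makes $\alpha$ measurable. Since $j_U(\lambda)=\lambda$, Łoś's theorem gives a cardinal below $\alpha$ with the same property, a contradiction. ∎

Infinitely many Woodin cardinals above $\alpha$ survive in this model. So the Iterability Theorem is false if its strongly compact cardinal is assumed only to be measurable.
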